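\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Que}{Question}
\newtheorem{Corl}{Corollary}
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Prop}[Lm]{Proposition}
\newtheorem{Def}[Lm]{Definition}

\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}
\def\eps{\varepsilon}
\def\diffM{\operatorname{Diff}^1(M)}

\title{Generic non-hyperbolic homoclinic classes are supports of non-hyperbolic ergodic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for a $C^1$-generic diffeomorphism of a closed manifold, a homoclinic class is either uniformly hyperbolic or equal to the support of an ergodic measure with a zero Lyapunov exponent. No assumption is made on the dominated splittings of the class or on the indices of its saddles.
\end{abstract}

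\section{Introduction}

How much of a non-hyperbolic set can be seen by a single non-hyperbolic measure? Here an ergodic measure is \emph{non-hyperbolic} if one of its Lyapunov exponents vanishes. We study this problem for homoclinic classes.

Let $P$ be a hyperbolic saddle of a diffeomorphism $f$ of a closed manifold $M$. We write $\cO(P)$ for its orbit and $W^s(P)$, $W^u(P)$ for the invariant manifolds of this orbit. The \emph{index} of $P$ is $\dim W^s(P)$. The transverse intersections of $W^s(P)$ and $W^u(P)$, including $\cO(P)$, are the \emph{homoclinic points} of $P$. Their closure is the \emph{homoclinic class} $H(P,f)$. An invariant splitting $E\oplus G$ over a compact invariant set is \emph{dominated} if $\|Df^k|E_x\|\,\|Df^{-k}|G_{f^kx}\|<1/2$ for some $k$ and all $x$.

Using the method of \cite{GIKN}, D\'\i az and Gorodetski \cite{DG} showed that $C^1$-generically a homoclinic class with saddles of different indices carries a non-hyperbolic ergodic measure. Bonatti, D\'\i az and Gorodetski \cite{BDG} then raised the following problem.

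\begin{Que}\label{q}
Which non-hyperbolic homoclinic classes are supports of non-hyperbolic ergodic measures?
\end{Que}

They proved that a generic class is such a support under two hypotheses: it has a dominated splitting $E\oplus F\oplus G$ with $\dim F=1$, and it contains saddles of indices $\dim E$ and $\dim E+1$. We remove both hypotheses.

\begin{Thm}\label{t.main}
There is a residual subset $\cG$ of $\diffM$ such that, for every $f\in\cG$ and every homoclinic class $H$ of $f$, the following are equivalent:
\begin{itemize}
\item $H$ is not uniformly hyperbolic;
\item $H=\operatorname{supp}\mu$ for some non-hyperbolic ergodic measure $\mu$ of $f$.
\end{itemize}
\end{Thm}

The closest earlier result is due to Cheng, Crovisier, Gan, Wang and Yang \cite{CCGWY}. They found a non-hyperbolic ergodic measure \emph{inside} every generic non-hyperbolic class. They obtained full support in two cases: when the class has saddles of different indices, and when it has no dominated splitting corresponding to the index of its saddles. They left the general case open. Other extensions of \cite{BDG} give robustness \cite{BBD,BZ}, positive entropy \cite{BDKw}, or several zero exponents \cite{WZ}. None of them applies to the remaining case, where the class is dominated and all its saddles have the same index. The method of \cite{GIKN} cannot be run there, because no saddle of the class pushes the central exponent across zero. We show that this case does not occur.

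\begin{Thm}\label{t.index}
Let $f\in\cG$, and let $H$ be a homoclinic class of $f$ with a dominated splitting $E\oplus G$. If all the periodic points of $H$ have index $\dim E$, then $H$ is hyperbolic.
\end{Thm}

Far from homoclinic tangencies, the stable/unstable splitting of a saddle extends to a dominated splitting of its class \cite{G2}. Hence we have the following consequence.

\begin{Corl}
If $f\in\cG$ is far from homoclinic tangencies, then every non-hyperbolic homoclinic class of $f$ contains saddles of different indices.
\end{Corl}

Theorem~\ref{t.index} is related to the density conjecture of Palis. For generic diffeomorphisms far from all tangencies and all heterodimensional cycles, Crovisier and Pujals \cite{CP} proved that quasi-attractors are hyperbolic. Under the same global hypothesis, F.~Yang and J.~Yang \cite{YY} have announced the hyperbolicity of all homoclinic classes. The hypothesis of Theorem~\ref{t.index} concerns only the given class, and we do not use \cite{YY}.

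Let us comment on the limits of Theorem~\ref{t.main}. It is false without genericity \cite{CLR}, and it is false for chain recurrence classes without periodic points \cite{BCS}. We do not obtain positive entropy. By Ruelle's inequality, that would imply the hyperbolicity of generic homoclinic classes on surfaces, a part of Smale's conjecture for which a proof is announced in \cite{Sh}. We also do not settle the conjectures of \cite{BDG} about open and dense sets.

The paper is organized as follows. Section~\ref{s.generic} collects generic properties and recalls how strong connections generate cycles. Section~\ref{s.product} gives a local product structure to a class as in Theorem~\ref{t.index} and to its continuations. The two main steps come next. In Section~\ref{s.connect} a connecting argument for two orbits at once excludes strong stable connections at points with an expanding future; this is close to a question of \cite{BC2}. In Section~\ref{s.smooth} a pressure estimate and a Denjoy argument give hyperbolicity for the nearby $C^2$ Kupka--Smale diffeomorphisms, and we deduce both theorems.

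\section{Homoclinic classes: generic properties and strong connections}\label{s.generic}

\subsection{Generic properties}

A point is \emph{attainable} from another one if it can be reached from it by pseudo-orbits with arbitrarily small jumps. There is a residual set $\cG\subset\diffM$ such that the following hold for every $f\in\cG$, for its inverse, and for every saddle $P$, of index $i$, whose class $H=H(P,f)$ is non-trivial. We write $P_g$ for the continuation of $P$.

\begin{description}
\item[R1)] The periodic points of $f$ are hyperbolic. The set $H$ is a chain recurrence class, and every point attainable from $P$ lies in $\overline{W^u(P)}$. See \cite{BC1}.

\item[R2)] If $H$ contains saddles of different indices, or has no dominated splitting $E\oplus G$ with $\dim E=i$, then $H$ is the support of a non-hyperbolic ergodic measure. See \cite[Proposition 1.1 and Theorem B]{CCGWY}.

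\item[R3)] If $f$ is a limit of diffeomorphisms $g$ with a heterodimensional cycle between $P_g$ and a saddle of index $i-1$, then $H$ contains a saddle of index $i-1$. See \cite{BDKi} and \cite[Section 2]{CCGWY}.

\item[R4)] Suppose that all periodic points of $H$ have index $i$, that $H$ has a dominated splitting $E\oplus G$ with $\dim E=i$, and that $E$ is not uniformly contracted. Then $E$ has a dominated splitting $E^s\oplus E^c$, where $E^s$ is uniformly contracted (possibly zero) and $\dim E^c=1$. Moreover, there are saddles homoclinically related to $P$ whose exponent along $E^c$ is arbitrarily close to $0$. This combines \cite{W} and \cite{BCDG}; see \cite[Sections 2 and 3]{CCGWY}.

\item[R5)] If $f$ lies in the closure of the interior of $\{g: H(P_g,g)\text{ is hyperbolic}\}$, then $H$ is hyperbolic. Indeed, the boundary of an open set is nowhere dense, and countably many local continuations account for all saddles.
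\end{description}

We use Hayashi's connecting lemma \cite{H} in the following form, given by the perturbation boxes of \cite[Section 2]{BC1}.

\begin{Lm}[Connecting lemma]\label{l.connect}
Given $g\in\diffM$ and a neighborhood $\cU$ of $g$, there are $N\ge1$ and $\rho>1$ with the following property. Let $B_j=B(z_j,r_j)$ be finitely many sufficiently small closed balls such that the sets $g^t(B_j)$, $0\le t\le N$, are pairwise disjoint. Let $w_0,\dots,w_n$ be a sequence whose endpoints lie outside these sets. Suppose that for each $k$ either $w_{k+1}=g(w_k)$, or both points lie in one ball $B(z_j,r_j/\rho)$. Then there is $h\in\cU$, equal to $g$ outside these sets, such that $w_n$ is on the forward $h$-orbit of $w_0$.
\end{Lm}

\subsection{Standing assumptions}

Until Section~\ref{ss.end} we fix $f\in\cG$ and a non-trivial class $H=H(P,f)$ as in Theorem~\ref{t.index}, with $i=\dim E$. We call $E$ \emph{weak} if it is not uniformly contracted, so that {\bf R4)} applies. Every statement about $E$ has a counterpart for $G$ and the inverse maps. We fix saddles $Q,Q'$ homoclinically related to $P$, the three orbits being distinct.

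Let $U$ be a small compact neighborhood of $H$, and let $\cU$ be a small open neighborhood of $f$, which will be shrunk finitely many times. For $g\in\cU$ the chain recurrence class of $P_g$ lies in the interior of $U$, and the splittings continue to the maximal invariant set $\Lambda_g$ of $g$ in $U$. Put $H_g=H(P_g,g)$. Homoclinic classes vary lower semicontinuously and chain recurrence classes upper semicontinuously, so $H_g\to H$ as $g\to f$.

Take a smooth adapted metric \cite{G1} for which the bundles of $f$ are almost orthogonal. There are at most four bundles, since each of $E$ and $G$ is either uniform or split by {\bf R4)}. Let $|v|$ be the largest of the norms of the components of $v$, and put
$$
a(x)=\|Dg|E_x\|,\qquad b(x)=\|(Dg|G_x)^{-1}\|^{-1}.
$$
There is $\kappa>0$ such that, for $g\in\cU$, we have $a\le e^{-5\kappa}b$ on $\Lambda_g$, and the averages of $-\log a$ and $\log b$ over $\cO(P_g)$ are at least $4\kappa$. If $E$ is not weak, then $a\le e^{-4\kappa}$. If $E$ is weak, then
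$$
a=\|Dg|E^c\|,\qquad \|Dg|E^s\|\le e^{-5\kappa}\min(1,a).
$$
In the latter case $W^{ss}(x)$ is the strong stable manifold of the point $x$, tangent to $E^s$. Let $K>2$ bound $\|Dg\|$, $\|Dg^{-1}\|$ and their product.

The \emph{chord} from $x\in\Lambda_g$ to a nearby point $y$ is $v=\exp_x^{-1}(y)$. It is a \emph{$G$-chord} if $|v^G|\ge|v^E|$, and an \emph{$E$-chord} otherwise. It is an \emph{$s$-chord} if $|v^s|=|v|$. The image of the chord is the chord from $gx$ to $gy$. Fix $\eps_0>0$ so small that, at distances of order $\eps_0$, the functions $\log a$ and $\log b$ vary by less than $\kappa/2$ and the following hold. Here $a$ and $b$ may be evaluated at any point of $\Lambda_g$ within $\eps_0$ of $x$.
\begin{description}
\item[C1)] The image of a $G$-chord $v$ is a $G$-chord of length at least $e^{-\kappa}b\,|v|$.
\item[C2)] The $E$-component of the image of an $E$-chord $v$ has length at most $e^{\kappa}a\,|v|$.
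\item[C3)] The preimage of an $s$-chord $v$ is an $s$-chord of length at least $e^{4\kappa}|v|$.
\end{description}
We also require that the points of $\cO(P_g)\cup\cO(Q_g)\cup\cO(Q'_g)$ be more than $10K\eps_0$ apart.

The plaque family theorem \cite[Theorem 5.5]{HPS} gives locally invariant families of $C^1$ discs $W^{cs}(x)$ and $W^{cu}(x)$, $x\in\Lambda_g$. They are tangent at $x$ to $E_x$ and $G_x$, and depend continuously on $x$. They are graphs of small slope, whose size is independent of $g\in\cU$ and may be assumed much larger than $\eps_0$. Distances within a plaque are measured in the graph coordinate, and $W^{cs}_r(x)$, $W^{cu}_r(x)$ are the discs of radius $r$.

\subsection{Strong connections and cycles}

\begin{Def}
Suppose that $E$ is weak. A periodic point $R\in\Lambda_g$ is \emph{admissible} if $G$ is expanded along its orbit and its strong unstable manifold tangent to $G$ meets $W^s(P_g)$ transversely. A \emph{strong connection} of $g$ is a pair $(x,y)$, where $x$ is a homoclinic point of $P_g$ or an admissible periodic point, and
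$$
y\in\big(W^{ss}(x)\cap W^u(P_g)\big)\setminus\overline{\cO(x)}.
$$
\end{Def}

The next argument is due to Pujals; see \cite[Section 2.5]{CP}.

\begin{Lm}\label{l.cycle}
If $E$ is weak and $\cU$ is small, then no $g\in\cU$ has a strong connection. Moreover, every admissible periodic point $R$ of $g\in\cU$ satisfies
\begin{equation}\label{e.per}
W^{ss}(R)\cap\overline{W^u(P_g)}\subset\{R\}.
\end{equation}
\end{Lm}

\begin{proof}
Given $0<\eps<\kappa$, take a saddle $R_0$ homoclinically related to $P$ with central exponent in $(-\eps,0)$. Let $g$ be so close to $f$ that $R_0$ keeps these properties, and suppose that $g$ has a strong connection $(x,y)$.

We first obtain a strong connection at an admissible periodic point $R$ with central exponent larger than $-\eps$. If $x$ is periodic with non-negative central exponent, take $R=x$. Otherwise $x$ is a homoclinic point of $P_g$ or a saddle homoclinically related to $P_g$. Add finitely many transverse heteroclinic orbits, different from that of $y$, to $\overline{\cO(x)}\cup\cO(P_g)\cup\cO(R_0)$, so as to form a chain transitive hyperbolic set not containing $y$. Shadowing gives saddles $R_n\to x$ whose orbits accumulate only on this set and spend a proportion of time tending to $1$ near $\cO(R_0)$. They are uniformly hyperbolic, hence homoclinically related to $P_g$ for all maps in a fixed neighborhood of $g$. There are points $y_n\in W^{ss}(R_n)$ tending to $y$. For large $n$, a fixed small ball around $g^{-1}y$ misses $\cO(R_n)$, the forward orbit of $y_n$, and the points $g^{-k}y$, $k\ge2$. An arbitrarily small perturbation in this ball sends $g^{-1}y$ to $y_n$. Take $R=R_n$.

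Now multiply the central derivative at each point of $\cO(R)$ by $e^t$, $0\le t\le2\eps$. Along this path $E^s$ and $G$ remain strong stable and strong unstable directions. Gourmelon's version of the Franks lemma \cite{G3} realizes such a path by a perturbation of size $O(\eps)$, supported arbitrarily near $\cO(R)$, which preserves the corresponding local strong manifolds outside an arbitrarily small neighborhood of $\cO(R)$. Then $R$ has index $i-1$ and forms a cycle with the continuation of $P$. Since $\eps$ is arbitrary, {\bf R3)} shows that $f$ is not a limit of diffeomorphisms with strong connections.

Finally, suppose that $y\ne R$ lies in $W^{ss}(R)\cap\overline{W^u(P_g)}$. Apply Lemma~\ref{l.connect} to one small ball around $y$, to put a forward iterate of $y$ on $W^u(P_g)$. If $R\notin\cO(P_g)$, the perturbation can be chosen to avoid a heteroclinic orbit that makes $R$ admissible. This creates a strong connection in $\cU$, which is impossible.
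\end{proof}

\section{Local product structure}\label{s.product}

The next two lemmas are in the spirit of Crovisier's central models \cite{C} and of the chain-hyperbolic classes of \cite{CP}.

\begin{Lm}\label{l.arc}
Suppose that $E$ is weak. There is no non-trivial continuum $I\subset H$ such that, for every $k\ge0$, the set $f^{-k}(I)$ has diameter at most $\eps_0$ and all its chords are $E$-chords.
\end{Lm}

\begin{proof}
By {\bf C3)}, none of these chords is an $s$-chord. By domination, after replacing $I$ with a preimage, all its chords are close to the direction $E^c$. Thus $I$ is an arc. Applying {\bf C2)} to a fixed chord of $I$ gives $\prod_{j=1}^k e^\kappa a(f^{-j}z)\ge C^{-1}$ for all $z\in I$ and $k\geq 1$. Hence
$$
\prod_{j=1}^k b(f^{-j}z)\ge C^{-1}e^{4\kappa k}.
$$
So for small $r$ the discs $W^{cu}_r(z)$, $z\in I$, shrink under backward iteration. By {\bf R1)} they lie in $\overline{W^u(P)}$.

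Let $z_0$ be an interior point of $I$. These discs form a topological disc of dimension $1+\dim G$ which crosses $W^{ss}_{\rm loc}(z_0)$ with degree $\pm1$. It therefore meets $W^{ss}_{\rm loc}(R)$ for every saddle $R$ homoclinically related to $P$ and close to $z_0$. By \eqref{e.per}, it contains $R$. Consequently the backward orbits of any two such saddles are eventually $2\eps_0$-close. But one of them can be chosen to spend nine tenths of its period within $\eps_0$ of $\cO(P)$, and another to do the same for $\cO(Q)$. This is a contradiction.
\end{proof}

A \emph{$\delta$-sequence over $x$} is a sequence $u_k\in W^{cs}(g^kx)$, $k\ge0$, with $d(u_0,x)\le\delta$ and $d(gu_k,u_{k+1})\le\delta$.

\begin{Lm}\label{l.trap}
For every $0<\eps\le\eps_0/10$ there is $\delta>0$ such that, for $g$ close to $f$ and $x\in H_g$, every $\delta$-sequence over $x$ satisfies $d(u_k,g^kx)\le\eps$ for all $k$. Moreover, $W^{cs}_\delta(x)\subset\overline{W^s(P_g)}$. The corresponding statements hold for $W^{cu}$ and $g^{-1}$.
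\end{Lm}

\begin{proof}
This is clear if $E$ is uniformly contracted, so let $E$ be weak.

We first treat true orbits over a homoclinic point $x$. Let $r$ be the largest radius such that $g^k(W^{cs}_r(x))\subset W^{cs}_\eps(g^kx)$ for all $k\ge0$. By {\bf C2)} these iterates shrink exponentially, so they lie in $W^s(P_g)$. By maximality of $r$, one of them reaches the boundary of $W^{cs}_\eps(g^kx)$. Suppose that $r\to0$ along a sequence $g_n\to f$. The corresponding times $k$ tend to infinity, and these iterates accumulate on a non-trivial continuum $I$. Its points are attainable from $P$, because $r\to0$. Also $P$ is attainable from them, because the iterates lie in $W^s(P_{g_n})$. So $I\subset H$, contradicting Lemma~\ref{l.arc}. Hence $r\ge\delta'$ for some $\delta'\in(0,\eps]$ and all $g$ near $f$. By continuity, $W^{cs}_{\delta'}(x)\subset\overline{W^s(P_g)}$ for every $x\in H_g$.

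Now suppose that there are $g_n\to f$, $\delta_n\to0$, and $\delta_n$-sequences over $x_n\in H_{g_n}$ that leave the plaques of radius $\delta'$. The set $T_k$ of the $k$-th terms of all $\delta_n$-sequences over $x_n$ is connected, contains $g_n^kx_n$, and varies continuously with $\delta_n$. Decreasing $\delta_n$, we find $k_n$ such that $T_k\subset W^{cs}_{\delta'}(g_n^kx_n)$ for $k\le k_n$, and $T_{k_n}$ reaches the boundary. Again $k_n\to\infty$. A limit of the sets $T_{k_n}$ is attainable from $P$ since $\delta_n\to0$, and $P$ is attainable from it by the first part. This contradicts Lemma~\ref{l.arc}.
\end{proof}

Thus for each $\eps$ there is $\delta(\eps)\le\eps$, which we also take to satisfy Lemma~\ref{l.trap}, with the following property. If $g$ is close to $f$ and $x,y\in H_g$ are $\delta(\eps)$-close, then $W^{cs}(x)$ and $W^{cu}(y)$ meet at one point $[x,y]$, at distance $O(d(x,y))$ from $x$. The forward orbit of $[x,y]$ is $\eps$-close to that of $x$, and its backward orbit is $\eps$-close to that of $y$. It lies in $W^s(P_g)$ if $x$ does, and in $W^u(P_g)$ if $y$ does. In particular it is a homoclinic point if $x$ and $y$ are. By continuity it always belongs to $H_g$.

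We fix
$$
\eps_1=\eps_0/100,\qquad \delta_1=\delta(\eps_1),\qquad \eps_2=\delta_1/(10K),\qquad \delta_2=\delta(\eps_2).
$$
We shrink $\cU$ for the last time, so that the above holds for $\eps_1$ and $\eps_2$, and so that each $H_g$ is within Hausdorff distance $\delta_2/10$ of $H$. Taking the bracket with a nearby homoclinic point shows that every periodic point of $H_g$ along which $G$ is expanded is admissible. So \eqref{e.per} applies to it.

\begin{Lm}\label{l.cont}
If $g\in\cU$ and $H_g$ is hyperbolic, then $H_h$ is hyperbolic for every $h$ close to $g$.
\end{Lm}

\begin{proof}
Two homoclinic points of $P_h$ whose full orbits are $\eps_0$-close coincide. Indeed, a non-zero $G$-chord between them would grow without bound in the future, and an $E$-chord would do so in the past.

Let $\phi$ conjugate $H_g$ to its hyperbolic continuation. It sends homoclinic points to homoclinic points. We may assume that $\phi$ is $\delta_2/10$-close to the identity and that $h$ is $\delta_2/10$-close to $g$. Let $(z_k)$ be a homoclinic orbit of $P_h$. We claim that for every $n$ there is a homoclinic point $u$ of $P_g$ with $d(g^ku,z_k)\le2\eps_2$ for all $k\le n$.

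For very negative $n$, take $u\in\cO(P_g)$. If $u$ works for $n-1$, then $d(g^nu,z_n)\le\delta_1/2$. Choose a homoclinic point $v$ of $P_g$ within $\delta_2/2$ of $z_n$. Form $w=[v,g^nu]$ for $g$ and $w'=[\phi(v),z_n]$ for $h$. The $h$-orbits of $\phi(w)$ and $w'$ are $\eps_0$-close, so $\phi(w)=w'$. The backward orbit of $w'$ is $\eps_2$-close to that of $z_n$. Therefore $g^{-n}w$ works for $n$, which proves the claim.

For large $n$ we can take $v\in\cO(P_g)$ in this step. Then the orbits of $w'$ and $z_n$ are $\eps_0$-close, so $z_n=\phi(w)$. Thus $H_h\subset\phi(H_g)$.
\end{proof}

\section{Main construction: connecting two orbits}\label{s.connect}

In this section $E$ is weak. A point $x\in H_g$ is \emph{expanding} if there is $C$ such that
$$
\prod_{j=k}^{k+n-1}b(g^jx)\ge C^{-1}e^{2\kappa n}\qquad\text{for all }k,n\ge0.
$$

\begin{Prop}\label{p.ss}
If $g\in\cU$ is Kupka--Smale and $x\in H_g$ is expanding, then $W^{ss}(x)\cap H_g=\{x\}$.
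\end{Prop}

To create a strong connection we have to move one branch of $W^u(P_g)$ without disturbing another. We take for the second branch the first one to arrive near any pair of points that are almost on one strong stable leaf. This choice leaves a free corridor along which the other branch can be moved.

\begin{proof}
Suppose that $y\ne x$ lies in $W^{ss}(x)\cap H_g$, and write $x_n=g^nx$, $y_n=g^ny$. For large $n$, the points $y_n$ and $[x_n,y_n]$ are joined by a $G$-chord and have close forward orbits. Since $x$ is expanding, they coincide by {\bf C1)}. So $y_n\in W^{cs}(x_n)$.

Let $T_n\subset W^{cs}_{\eps_2}(x_n)$ be the set of $n$-th terms of $\delta_2$-sequences over $x$. For $u\in W^{cs}(x_n)$ put
$$
\psi_n(u)=d\big(u,g(T_{n-1})\big)/\delta_2 .
$$
If $\psi_n(u)\le1$, then $u\in T_n$, we have $\psi_{n+1}(gu)=0$, and the forward orbit of $u$ stays $\eps_2$-close to that of $x_n$.

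Choose $c_1>0$ with $Kc_1+e^{-5\kappa}\le1-2c_1$. Put $c=c_1/(2K)$ and $c'=c/20$. Let $N,\rho$ be given by Lemma~\ref{l.connect} for $g$ and $\cU$. Fix an integer $m\ge10\rho/c'$ and put $\eta=K^{-2m(N+1)}$. The last parameter is a length $\ell>0$, which will tend to $0$.

\medskip\noindent\emph{Step 1: the first arrival.}
For distinct $u,u'\in H_g\cap W^{cs}(x_n)$, with chord $v$ from $u$ to $u'$, put
$$
\beta_n(u,u')=\frac{|v^c|}{\eta|v^s|}+\frac{|v^s|}{\ell}+\psi_n(u),
$$
with $\beta_n=\infty$ if $v^s=0$. Call $\{u,u'\}$ an \emph{aligned pair} if $\beta_n(u,u')\le1$ or $\beta_n(u',u)\le1$. A point $z$ is \emph{marked} if, for some $n$ and some aligned pair $\{u,u'\}\subset W^{cs}(x_n)$, it lies in $H_g\cap W^u(P_g)\cap W^{cs}(x_n)$ and the chord $w$ from $u$ to $z$ satisfies
$$
|w^s|+|w^c|/\eta\le c\,|v^s|.
$$
The pair $\{x_n,y_n\}$ is aligned for large $n$. Hence marked points exist: take $[x_n,q]$ with $q$ a homoclinic point very close to $x_n$.

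For $z\in W^u(P_g)$, let $t^-(z)$ be the least $t\ge0$ such that $d(g^{-k}z,\cO(P_g))\le\eps_1$ for all $k\ge t$. Define $t^+$ on $W^s(P_g)$ in the same way. There is a constant $t_*$ such that the values of $t^-$ at two points with $3\eps_1$-close backward orbits differ by at most $t_*$, and likewise for $t^+$. Let $t_{\min}$ be the least value of $t^-$ on marked points. Choose a marked point $z$ that realizes it, with its data $n,u,u'$.

Now let $\ell\to0$ along a sequence, passing to subsequences so that all bounded quantities converge. The symbols $o(\cdot)$ and $O(\cdot)$ refer to this limit. Put $r=|v^s|$, and let $\alpha,\tau,\psi$ be the limits of the three terms of $\beta_n(u,u')$. Then $\alpha+\tau+\psi\le1$. If $\alpha\le c_1$, replace $z,u,u'$ by their images and $n$ by $n+1$. The new limits satisfy $\alpha\le Kc_1$, $\tau\le e^{-5\kappa}$, $\psi=0$, so the new pair is aligned. In either case we now have
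\begin{equation}\label{e.slack}
\alpha+\tau+\psi\le1,\qquad \tau+\psi\le1-c_1,\qquad t^-(z)\le t_{\min}+1.
\end{equation}
Give the point $\exp_u(w)$ the coordinates
$$
\big(w^s/r,\ w^c/(\eta r),\ w^G/(\eta r)\big).
$$
Up to $o(1)$, and for a suitable orientation of $E^c_u$,
$$
u=(0,0,0),\qquad u'=(e,\alpha,0),\qquad z=(z^s,z^c,0),
$$
where $|e|=1$ and $|z^s|+|z^c|\le Kc$. The plaque $W^{cs}(x_n)$ is tangent to $E_u$ at $u$, since the forward iterates of its tangent space stay near $E$. On bounded sets of coordinates, this plaque, the plaques centered at points of $H_g$, and the strong stable manifolds therefore converge to affine spaces parallel to the coordinate planes. In the limit a bracket $[q,q']$ has the first two coordinates of $q'$ and the third coordinate of $q$.

\medskip\noindent\emph{Step 2: there are no short returns.}
We claim that
\begin{equation}\label{e.return}
d(u,\cO(P_g))/r\to\infty,\qquad d(g^ku,u)/r\to\infty\quad\text{for each }k\ne0.
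\end{equation}
This is clear unless $u$ converges to a periodic point $R$. In that case $G$ is expanded along $\cO(R)$, so \eqref{e.per} holds. As $R$ is hyperbolic, it suffices to show that $d(u,R)/r\to\infty$.

Suppose that $d(u,R)=O(r)$. Then the chord from $R$ to one of $u,u'$ has an $E^s$-component comparable to its length. After boundedly many backward iterates it is an $s$-chord. By {\bf C3)} it remains one until its length first exceeds $\eps_1$. A limit of its endpoint at that time is a point of $H_g\setminus\cO(R)$ on the strong stable manifold of $\cO(R)$. This contradicts \eqref{e.per} and proves \eqref{e.return}.

Let $\Delta$ be the box where the three coordinates have norm at most $3$. By \eqref{e.return}, the time between two visits of an orbit to $\Delta$, or to any fixed enlargement of $\Delta$, tends to infinity.

\medskip\noindent\emph{Step 3: the corridor.}
Let $\sigma$ be the segment of points $(e,t)$ with $t$ between $\alpha$ and $z^c$. We claim that for small $\ell$:
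\begin{quote}
$(*)$ every point of $H_g\cap W^u(P_g)\cap W^{cs}(x_n)$ whose first two coordinates are each within $c'+o(1)$ of those of a point $(e,t)\in\sigma$ is marked.
\end{quote}
If $|t-\alpha|\le c/2$, the point is marked because it is close to $u'$; indeed $c/2+2c'<c$. Otherwise $|t|\le\max(\alpha-c/2,Kc)$. By \eqref{e.slack}, the value of $\beta_n$ from $u$ to this point is then at most
$$
\frac{|t|+c'}{1-c'}+\tau(1+c')+\psi+o(1)\le1-\frac c2+4c'+o(1)<1.
$$
So the point belongs to an aligned pair, and is marked. This proves $(*)$.

For $p\in G_u$, let $\Omega(p,\lambda)$ be the set of points whose three coordinates are each within $\lambda$ of those of a point of $\sigma\times\{p\}$.

\medskip\noindent\emph{Step 4: a future that avoids the corridor.}
We construct a homoclinic point $\hat x$ with coordinates $(z^s,z^c,p)+o(1)$, where $|p|\le3c'$. Its backward orbit will be $2\eps_1$-close to that of $z$, and its forward orbit will avoid $\Omega=\Omega(p,c')$.

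Among the homoclinic points in $\Delta$, choose $w$ with the least value of $t^+$. We first note that a point $q=[w,q']$ with $q'\in H_g\cap W^u(P_g)\cap\Delta$ has no positive iterate in $\Delta$. Suppose that $g^kq\in\Delta$ with $k>0$. Then $k\to\infty$ and
$$
t^+(w)\le t^+(g^kq)\le\max\big(0,\ t^+(w)+t_*-k\big).
$$
So $t^+(w)=0$, and $q$ is in the local stable manifold of $\cO(P_g)$. It follows that $d(g^kq,\cO(P_g))\le\frac12d(q,\cO(P_g))$. Since $d(q,g^kq)=O(r)$, we get $d(q,\cO(P_g))=O(r)$, contrary to \eqref{e.return}.

If the third coordinate of $w$ has norm at most $3c'$, take $\hat x=[w,z]$.

Otherwise we take $p=0$. Fix a finite $\delta_1$-dense set of homoclinic points in $H_g$, independent of $\ell$. For large $j$, pick a point $q$ of this set within $\delta_1$ of $g^jz$, and put $z_1=g^{-j}[q,g^jz]$. The forward orbit of $z_1$ follows a piece of the orbit of $x$ and then the orbit of $q$. Along it, $G$-chords are therefore expanded at the rate $e^\kappa$, with a constant independent of $\ell$ and $j$. In particular we can choose $j$ so that $d(z_1,z)=o(r)$.

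Let $\Delta'$ be the part of $\Delta$ where the third coordinate has norm at most $2c'$. If $z_1$ never returns to $\Delta'$, take $\hat x=z_1$. If it first returns at time $k_1$, take
$$
\hat x=g^{-k_1}[w,g^{k_1}z_1].
$$
The point $g^{k_1}\hat x$ is outside $\Omega$ because of its third coordinate, and the later iterates are outside $\Delta$. For $0\le k\le k_1$ we have
$$
d(g^k\hat x,g^kz_1)=O\big(re^{-\kappa(k_1-k)}\big).
$$
As $k_1\to\infty$, this gives $d(\hat x,z)=o(r)$. If $g^k\hat x\in\Omega$ with $0<k<k_1$, then $k_1-k\to\infty$ by Step 2. Hence $g^kz_1\in\Delta'$, contrary to the choice of $k_1$.

In all cases $\hat x$ itself is outside $\Omega$, because of its first coordinate.

\medskip\noindent\emph{Step 5: the past of $\hat x$ avoids the corridor.}
Suppose that $z'=g^{-k}\hat x\in\Omega$ with $k>0$. Then $k\to\infty$. By $(*)$ the point $[x_n,z']$ is marked, so
$$
t_{\min}-t_*\le t^-(z')\le\max\big(0,\ t_{\min}+1+t_*-k\big).
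$$
This forces $t_{\min}\le t_*$. Then $\hat x$ and $z'$ lie in a fixed compact part of $W^u(P_g)$, which is an embedded manifold tangent to $G$ at these points. For small $r$ they are therefore joined by a $G$-chord. But this chord has an $E^s$-component of length at least $r/2$ and a $G$-component of length at most $\eta r$. This contradiction shows that the whole orbit of $\hat x$ avoids $\Omega$.

\medskip\noindent\emph{Step 6: the perturbation.}
The point $\hat y=[\hat x,u']$ lies in $H_g\subset\overline{W^u(P_g)}$ and has coordinates $(e,\alpha,p)+o(1)$. There is a point $y^*\in W^{ss}_{\rm loc}(\hat x)$ with coordinates $(e,z^c,p)+o(1)$. Divide the segment from $\hat y$ to $y^*$ into $m$ equal parts by points $q_0=\hat y,q_1,\dots,q_m=y^*$. Put
$$
t_j=j(N+1),\qquad A_j=\|Dg^{t_j}|E^c_u\|,\qquad r_j=c'\eta rA_j/4,
$$
and let $B_j=B(g^{t_j}q_j,r_j)$ for $0\le j<m$. The distance from $g^{t_j}q_j$ to $g^{t_j}q_{j+1}$ is at most $(2+o(1))\eta rA_j/m$, which is less than $r_j/\rho$.

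We have $g^{-t_j}(B_j)\subset\Omega(p,c'/2)$. In the central coordinate this follows from the choice of $r_j$, in the third coordinate from domination, and in the first from the choice of $\eta$. By Step 2, the sets $g^t(B_j)$, $0\le t\le N$, are pairwise disjoint and miss $\cO(P_g)$. By Steps 4 and 5, they miss the orbit of $\hat x$. They also miss the forward orbit of $g^{t_m}y^*$. Indeed, if $g^ky^*\in\Omega(p,c'/2)$ with $k>0$, then $k\to\infty$, so $d(g^ky^*,g^k\hat x)=o(r)$ and $g^k\hat x\in\Omega$.

Consider a pseudo-orbit that starts in $W^u_{\rm loc}(P_g)$ very near $\cO(P_g)$ and arrives very near $\hat y$ at time $0$. At each time $t_j$, $j<m$, let it jump to $g^{t_j}q_{j+1}$, and let it end at $g^{t_m}y^*$. Lemma~\ref{l.connect} gives $h\in\cU$ with $g^{t_m}y^*\in W^u(P_h)$. The map $h$ equals $g$ near $\overline{\cO(\hat x)}$ and along the forward orbit of $g^{t_m}y^*$. Since $y^*\in\Omega$, the point $y^*$ is not in $\overline{\cO(\hat x)}$. So $(g^{t_m}\hat x,g^{t_m}y^*)$ is a strong connection of $h$, contradicting Lemma~\ref{l.cycle}.
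\end{proof}

We shall combine Proposition~\ref{p.ss} with the main theorem of \cite{BC2}. In our setting it reads as follows.

\begin{Lm}[Bonatti--Crovisier]\label{l.bc}
Let $Z\subset\Lambda_g$ be compact and invariant, with $W^{ss}(x)\cap Z=\{x\}$ for all $x\in Z$. Then $Z$ lies in the interior of a locally invariant $C^1$ submanifold that is tangent to $E^c\oplus G$ at the points of $Z$.
\end{Lm}

\section{Hyperbolicity of smooth continuations}\label{s.smooth}

Until Section~\ref{ss.end}, the bundle $E$ is weak for $f$, and $g\in\cU$ is a $C^2$ Kupka--Smale diffeomorphism. Constants may now depend on $g$. Put
$$
a_n(x)=\prod_{k=0}^{n-1}a(g^kx),\qquad S(x)=\sum_{n\ge0}a_n(x).
$$
We show that the invariant set $\{x\in H_g:S(x)=\infty\}$ is closed, and then that it is empty.

\subsection{A pressure estimate}

Call $n$ a \emph{record} of $y$ if $e^{\kappa n}a_n(y)\ge e^{\kappa l}a_l(y)$ for all $0\le l\le n$. By domination, a record satisfies
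\begin{equation}\label{e.record}
\prod_{k=l}^{n-1}b(g^ky)\ge e^{4\kappa(n-l)},\qquad 0\le l\le n.
\end{equation}

\begin{Lm}\label{l.dist}
For every $A$ there are $\gamma>0$ and $D>1$ with the following property. Let $y,z\in H_g$, and let $n$ be a record of $y$ with $\sum_{k\le n}a_k(y)\le A$. If $d(y,z)\le\gamma$ and $d(g^ky,g^kz)\le\eps_0$ for $0\le k\le n$, then $D^{-1}\le a_n(z)/a_n(y)\le D$.
\end{Lm}

\begin{proof}
Let $d_k$ be the length of the chord from $g^ky$ to $g^kz$. While these are $E$-chords we have $d_{k+1}\le(a(g^ky)+Cd_k)d_k$, because $g$ is $C^2$. For small $\gamma$, induction gives $d_k\le2d_0a_k(y)$. From the first $G$-chord on, $d_k\le Ce^{-3\kappa(n-k)}$ by {\bf C1)} and \eqref{e.record}. So $\sum_{k\le n}d_k$ is bounded in terms of $A$.

By domination and since $g$ is $C^2$, the angles $\theta_k$ between the spaces $E^c\oplus G$ at $g^ky$ and at $g^kz$ satisfy $\theta_{k+1}\le e^{-\kappa}\theta_k+Cd_k$. Here an angle is measured as the slope of one space over the other. The angles between the spaces $E$ satisfy the same inequality with time reversed. Both sequences thus have bounded sums. As $E^c=E\cap(E^c\oplus G)$, so do the angles between the central lines. Finally, $\log a$ is a Lipschitz function of the point and the central line.
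\end{proof}

\begin{Prop}\label{p.closed}
The set $\{x\in H_g:S(x)=\infty\}$ is closed.
\end{Prop}

\begin{proof}
Let $\Gamma\subset H_g$ be a hyperbolic set of index $i$ all of whose points are expanding. By Proposition~\ref{p.ss} and Lemma~\ref{l.bc}, it lies in a locally invariant submanifold tangent to $E^c\oplus G$. Ruelle's inequality for $g^{-1}$ on this submanifold gives $h(\nu)\le-\int\log a\,d\nu$ for every invariant measure $\nu$ on $\Gamma$. By the variational principle,
\begin{equation}\label{e.pressure}
P_{\rm top}(g|\Gamma,\log a)\le0.
\end{equation}
Suppose that $S(x)<\infty$ and that $x$ is a limit of points of $H_g$ with $S=\infty$. We construct a set $\Gamma$ violating \eqref{e.pressure}.

\medskip\noindent\emph{Entrance and exits.}
Let $\gamma,D$ be given by Lemma~\ref{l.dist} for $A=4S(x)+K+1$. Fix a homoclinic point $q$ so close to $x$ that, for all $y\in H_g$ near $x$, we have $d(y,q)\le\delta_2$ and $d([y,q],y)\le\gamma/2$.

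The transverse intersections of $W^u(P_g)$ with each of $W^s(P_g)$, $W^s(Q_g)$, $W^s(Q'_g)$ form a dense subset of $H_g$. By compactness there are a finite set $\cV$ of homoclinic points and an integer $T$ with the following property. Within $\delta_1/2$ of any point of $H_g$ there are three points of $\cV$ which, at a common time $s\in[0,T]$, are $\eps_0$-close to $\cO(P_g)$, $\cO(Q_g)$ and $\cO(Q'_g)$, respectively.

\medskip\noindent\emph{The loops.}
We choose inductively large integers $N_j\le N_j'$, with $N_{j+1}>N_j'+T$, and points $y^j\in H_g$ with $S(y^j)=\infty$. Given $N_j$, take $y^j$ so close to $x$ that, for $k\le N_j$, we have $d(g^ky^j,g^kx)\le\eps_1$ and $a_k(y^j)\le2a_k(x)$. Let $N'_j$ be the first time with
$$
\sum_{N_j\le k\le N_j'}a_k(y^j)\ge1.
$$
Then $\sum_{k\le N_j'}a_k(y^j)\le A$.

If $n$ is the last record of $y^j$ not exceeding $k$, then $a_k(y^j)\le e^{-\kappa(k-n)}a_n(y^j)$. So the terms of the displayed sum for which $n<N_j$ contribute at most
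$$
2(1-e^{-\kappa})^{-1}\max_{n<N_j}e^{-\kappa(N_j-n)}a_n(x).
$$
This is less than $1/2$ for large $N_j$, because $a_n(x)\to0$. Hence there is a set $I_j\subset[N_j,N_j']$ of records of $y^j$, all congruent modulo $T+1$, with
\begin{equation}\label{e.weight}
\sum_{n\in I_j}a_n(y^j)\ge\frac{1-e^{-\kappa}}{2(T+1)}.
\end{equation}

For $n\in I_j$, choose $v\in\cV$ within $\delta_1/2$ of $g^ny^j$, and $s\le T$, such that $g^sv$ is more than $\eps_0$ away from both $g^{n+s}y^j$ and $g^{n+s}x$. One of the three available points has this property. The \emph{loop} $(j,n)$ is the pseudo-orbit
$$
g^{-L}q,\dots,g^{-1}q,\quad y^j,\dots,g^{n-1}y^j,\quad v,\dots,g^{L'-1}v.
$$
Here $L>T$ is large and independent of the loop. The integer $L'\ge L$ differs from $L$ by less than the period of $P_g$, and is chosen so that $g^{L'}v$ and $g^{-L}q$ are near the same point of $\cO(P_g)$. Two loops $(j,n)$ and $(j',n')$ with $n<n'$ are at least $\eps_0-\eps_1$ apart at time $L+n+s$, which precedes the end of both.

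\medskip\noindent\emph{Concatenation.}
We claim that for large $L$ every finite concatenation of loops is $4\eps_1$-shadowed by a homoclinic orbit, which follows the past of $q$ before it and the future of the last exit point after it.

A single loop is $2\eps_1$-shadowed by the orbit of $[v,g^n[y^j,q]]$. To append a loop, take the bracket of the starting point of its shadowing orbit with the endpoint of the orbit already built. The orbits of these two points stay near $\cO(P_g)$ for $L-O(1)$ iterates in both directions. Their distance is therefore $o(1)$ as $L\to\infty$, uniformly in the loops. The new orbit $3\eps_1$-shadows the new loop. Its past differs from the old one by $G$-chords. By \eqref{e.record}, for large $L$ the product of $b$ over any $t$ consecutive terms of a concatenation that stop at the end of a loop is at least $C^{-1}e^{3\kappa t}$, with $C$ independent of $L$. By {\bf C1)}, the change made $t$ steps before the junction is $o(1)e^{-2\kappa t}$. The changes caused by all later junctions thus add up to less than $\eps_1$. This proves the claim.

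Let $z$ be the point of such an orbit that corresponds to the term $y^j$ of a loop $(j,n)$. Consider the chord from $[y^j,q]$ to $z$. If it is a $G$-chord, its length is $O(e^{-3\kappa n})$ by {\bf C1)}. Otherwise its $L$ preimages are $E$-chords, and its length is $O(e^{-3\kappa L})$ by {\bf C2)}. Taking $L$ and $N_1$ large, we get $d(z,y^j)\le\gamma$, so Lemma~\ref{l.dist} applies. The rest of the loop contracts $E^c$ by a factor that tends to $0$ as $L\to\infty$. We can therefore fix $L$ so that the product of $a$ along the passage through any loop $(j,n)$ lies between $c_2a_n(y^j)$ and $1/2$, where $c_2>0$ does not depend on the loop.

\medskip\noindent\emph{The contradiction.}
By \eqref{e.weight}, we can select finitely many loops with $\sum c_2a_n(y^j)\ge2$. Let $l$ be their greatest length, and let $\Gamma$ be the closure of the orbits built from them. Then $\Gamma\subset H_g$ is hyperbolic of index $i$, and its points are expanding.

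Give each concatenation the weight equal to the product of $a$ along its shadowing segment. The concatenations of $k$ loops have total weight at least $2^k$. So those of some length $t\le kl$ have total weight at least $2^k/(kl)$. Their shadowing segments are $(t,\eps_0/2)$-separated, as one sees at the first loop where two concatenations differ. Hence $P_{\rm top}(g|\Gamma,\log a)\ge(\log2)/l$, contradicting \eqref{e.pressure}.
\end{proof}

\subsection{A Denjoy argument}

The next proof uses the classical summability of the iterates of a gap, as in \cite{M2,PS}.

\begin{Prop}\label{p.contract}
We have $S(x)<\infty$ for every $x\in H_g$. Consequently, $E$ is uniformly contracted on $H_g$.
\end{Prop}

\begin{proof}
The second assertion follows from the first by compactness. If the first fails, Proposition~\ref{p.closed} gives a minimal set $Z\subset H_g$ on which $S=\infty$. Every ergodic measure on $Z$ has $\int\log a\ge0$, and hence $\int\log b\ge5\kappa$. So the product of $b$ over any $n$ consecutive iterates in $Z$ is at least $C^{-1}e^{4\kappa n}$. In particular, all points of $Z$ are expanding.

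The set $Z$ is not a periodic orbit. Such an orbit would have index $i-1$. As it is accumulated by $W^u(P_g)$, it is not a source, and $W^u(P_g)$ also accumulates on a point of its stable manifold outside the orbit. This contradicts \eqref{e.per}.

By Proposition~\ref{p.ss} and Lemma~\ref{l.bc}, $Z$ lies in a locally invariant submanifold $\Sigma$ tangent to $E^c\oplus G$. For small $r$, the discs $W^{cu}_r(y)$, $y\in Z$, are the local strong unstable manifolds tangent to $G$. We call them \emph{leaves}. By uniqueness of these manifolds they are hypersurfaces of $\Sigma$, and by Lemma~\ref{l.trap} they lie in $\overline{W^u(P_g)}$. In a small chart of $\Sigma$ they are disjoint or equal graphs. The \emph{height} of a point of $Z$ in the chart is the position at which its leaf meets a fixed transversal.

\medskip\noindent\emph{The set $Z$ is totally disconnected.}
Let $I\subset Z$ be a continuum of small diameter $r_0>0$. If the height is not constant on $I$, the leaves through $I$ cover a neighborhood in $\Sigma$ of some point of $I$. Take a saddle $R$ homoclinically related to $P_g$ and close to that point. Then $W^{ss}_{\rm loc}(R)$ meets a leaf. By \eqref{e.per}, $R$ lies on this leaf. Iterating backwards gives $R\in Z$, which is impossible.

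So $I$ lies in one leaf, and we argue as Ma\~n\'e does in \cite{M1}. For large $n$, the $g^n$-image of any continuum of diameter $r_0$ in a leaf contains two such continua at distance at least $r_0$ from each other. One of them misses a fixed ball of radius $r_0/3$ centered on $I$. Repeating this, we find a point of $I$ whose positive $g^n$-iterates all miss the ball. But $Z$ is a finite disjoint union of $g^n$-minimal sets, and $I$ lies in one of them. This is again impossible.

\medskip\noindent\emph{A gap.}
Take a non-empty open and closed subset $Z_0$ of $Z$ inside one chart, and a point $y\in Z_0$ of greatest height. Let $J_0$ be an arc of small length $r_1$ that starts at $y$, points upwards, and lies in a plaque of a locally invariant family for $g|\Sigma$ tangent to $E^c$. Let $J_{k+1}$ be the initial subarc of $g(J_k)$ of length $\min(r_1,|g(J_k)|)$.

If $r$ and $r_1$ are small, no leaf meets $J_k\setminus\{g^ky\}$. Indeed, if the leaf of $y'$ did, then $g^{-k}y'$ would be within $O(r+r_1)$ of $y$. It would thus belong to $Z_0$ and be higher than $y$.

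\medskip\noindent\emph{The holonomy along the leaves is Lipschitz.}
Take two close points on leaves. Let $d_k$ be the length of the chord between their $k$-th preimages, and let $\theta_k$ be the angle between the leaves there. While $d_k$ stays below a fixed small number,
$$
\theta_k\le e^{\kappa}\,\frac ab\,\theta_{k+1}+Cd_{k+1},\qquad d_k\ge e^{-\kappa}a\,d_{k+1},
$$
where $a$ and $b$ are evaluated along a nearby orbit of $Z$. The first inequality uses that $g$ is $C^2$, and the second that both points lie in $\Sigma$. Thus
$$
\frac{\theta_k}{d_k}\le\frac{e^{2\kappa}}{b}\,\frac{\theta_{k+1}}{d_{k+1}}+C.
$$
Iterate until $d_k$ reaches the fixed small number, at which time $\theta_k/d_k$ is bounded. If this never happens, let $k\to\infty$; the remainder in the first inequality then tends to $0$ by domination. In both cases $\theta_0\le Cd_0$. By Gronwall's inequality, the distance between two leaves is comparable, throughout a chart, to the difference of their heights.

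\medskip\noindent\emph{Summability.}
Cover $Z$ by the cores of finitely many charts much smaller than $r$, and take $r_1$ smaller still. Consider the times $k$ for which $g^ky$ lies in a given core and $J_k$ points to a given side. The heights of these points are distinct, since two points of one orbit on the same leaf would produce a periodic orbit in $Z$. By the last two paragraphs, the interval of length $C^{-1}|J_k|$ on that side of the height of $g^ky$ contains none of the other heights. These intervals are therefore disjoint, and $\sum_k|J_k|<\infty$.

In particular $J_{k+1}=g(J_k)$ for large $k$. The chord $v_k$ joining the ends of $J_k$ has $|v_k^c|$ comparable to $|J_k|$, and
$$
|v^c_{k+1}|=\big(a(g^ky)+O(|J_k|)\big)\,|v_k^c|.
$$
So $a_k(y)$ is comparable to $|J_k|$, and $S(y)<\infty$. This contradicts $y\in Z$.
\end{proof}

\subsection{End of the proofs}\label{ss.end}

\begin{proof}[Proof of Theorem~\ref{t.index}]
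A trivial class is hyperbolic, so let $H=H(P,f)$ be non-trivial and let $\cU$ be as above. Take a $C^2$ Kupka--Smale diffeomorphism $g\in\cU$. The bundle $E$ is uniformly contracted on $H_g$: by the choice of $\cU$ if $E$ is not weak, and by Proposition~\ref{p.contract} if it is. The same argument for the inverse maps shows that $G$ is uniformly expanded on $H_g$. So $H_g$ is hyperbolic, and by Lemma~\ref{l.cont} so is $H_h$ for every $h$ close to $g$. Such maps $g$ are dense in $\cU$. By {\bf R5)}, $H$ is hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
A hyperbolic set carries only hyperbolic measures. Conversely, let $H=H(P,f)$ be non-hyperbolic. By Theorem~\ref{t.index}, either $H$ contains saddles of different indices, or it has no dominated splitting $E\oplus G$ with $\dim E$ equal to the index of $P$. In both cases {\bf R2)} gives a non-hyperbolic ergodic measure whose support is $H$.
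\end{proof}

\end{document}
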